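\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,mathtools,enumerate,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem*{Question}{Question}

\newcommand{\efa}{\mathsf{EFA}}
\newcommand{\rca}{\mathsf{RCA}_0}
\newcommand{\vz}{\mathsf{V}^0}
\newcommand{\bl}{\mathsf{BL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\imp}{\rightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\en}{en}

\title{Szemer\'edi's theorem and the Green--Tao theorem in elementary arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Szemer\'edi's theorem and the Green--Tao theorem are provable in elementary function arithmetic $\efa$, uniformly in the density and in the length of the progression. In particular $\efa$ proves the finite van der Waerden theorem, as conjectured by Frittaion. The main ingredient is a short proof of Szemer\'edi's theorem with elementary bounds. We also show that, over bounded second-order arithmetic, the finite van der Waerden theorem is equivalent both to the totality of exponentiation and to the finite Brown lemma for the identity function.
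\end{abstract}

\maketitle

\section{Introduction}

This paper determines which axioms are needed to prove three classical theorems on arithmetic progressions. We write $[n]=\{0,\dots,n-1\}$, and $\log n$ for the length of the binary expansion of $n$. Progressions have positive common difference.

\begin{Theorem}[van der Waerden]\label{vdw}
For all $r,k$ there is $N$ such that each coloring $C\colon[N]\to[r]$ is constant on some progression of length $k$.
\end{Theorem}

\begin{Theorem}[Szemer\'edi \cite{Sze75}]\label{sz}
For all $r,k$ there is $N_0$ such that, for $N\ge N_0$, each $A\subseteq[N]$ with $|A|\ge N/r$ contains a progression of length $k$.
\end{Theorem}

\begin{Theorem}[Green and Tao \cite{GT08a}]\label{gt}
For all $r,k$ there is $M_0$ such that, for $M\ge M_0$, each set $A\subseteq[M]$ of primes with $|A|\ge M/(r\log M)$ contains a progression of length $k$.
\end{Theorem}

Friedman's grand conjecture \cite{Fri99} predicts that the finitary theorems published in the \emph{Annals of Mathematics}, such as Theorem \ref{gt}, are provable in the weak system $\efa=\mathsf I\Delta_0+\exp$; see Avigad \cite{Avi03} for a discussion. The three theorems above are natural test cases. A proof of any of them in $\efa$ must give a bound which is a tower of exponentials of fixed height, and their original proofs are very far from doing so.

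Shelah \cite{She88} found primitive recursive bounds for Theorem \ref{vdw}, and his proof goes through in $\rca$. Gowers \cite{Gow01} proved Theorem \ref{sz} with the elementary bound
\[ N_0=2^{2^{r^{G}}},\qquad G=2^{2^{k+9}}. \]
Much better bounds are now available for each fixed $k$; see Leng, Sah and Sawhney \cite{LSS24} and the recent preprint \cite{Ope26}. However, the truth of an elementary bound does not imply its provability in $\efa$. In his study of Brown's lemma, Frittaion \cite{Frit17} pointed out the difficulty of Gowers' argument in this respect, and left the provability of Theorem \ref{vdw} in $\efa$ as a conjecture. We prove this conjecture and its analogues for the other two theorems.

\begin{Theorem}\label{main}
$\efa$ proves van der Waerden's theorem, Szemer\'edi's theorem and the Green--Tao theorem, with $r$ and $k$ universally quantified.
\end{Theorem}

Since $\rca^*$ contains $\efa$, we obtain the following.

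\begin{Corollary}
$\rca^*$ proves that every set of positive upper Banach density, and in particular every piecewise syndetic set, contains arbitrarily long progressions.
\end{Corollary}

By contrast, the infinite van der Waerden theorem is equivalent to $\mathsf B\Sigma^0_2$ over $\rca^*$ \cite{Frit17}. Frittaion also asked how the finite versions of Brown's lemma and of van der Waerden's theorem compare over bounded arithmetic. In Section \ref{reversal} we answer this question and show that Theorem \ref{main} is optimal: over the bounded theory $\vz$, Theorem \ref{vdw} is equivalent to $\exp$, and so is the finite Brown lemma for the identity function.\smallskip

To prove Theorem \ref{main} we give a new proof of Szemer\'edi's theorem, short enough for every induction in it to be inspected. It yields the displayed bound with $G=2^{O(k^2)}$, which we have not tried to optimize. The plan is that of Gowers \cite{Gow01}. One shows that large Fourier coefficients are locally multilinear, by induction on the number of variables and interpolation between randomly chosen slices, and then one increases the density on a subprogression. The new point is to run the induction over functions that are positive definite in each variable separately. This class is closed under taking slices, and Lemma \ref{key} shows that a few slices in one direction supply all the frequencies needed to linearize the spectrum in another. This replaces the longest part of Gowers' argument.

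For the primes we follow the transference method of Green and Tao, as simplified by Conlon, Fox and Zhao \cite{CFZ15, Zha14}. The usual verification that the sieve majorant is pseudorandom relies on the zeta function (see \cite{CFZ14}). We replace it by a finite computation with rational numbers.

\section{Preliminaries}\label{prelim}

Our reference for fragments of arithmetic is \cite{HP93}. We identify $\efa$ with its conservative extension that has symbols for the elementary recursive functions and induction for bounded formulas in these symbols. Rationals, finite sets and finite functions are coded by numbers. Cardinalities, finite sums and finite products are elementary, and a quantifier over the functions between two given finite sets is bounded. Thus counting arguments are available, as are the inequalities of Cauchy--Schwarz, Markov and Chebyshev on finite probability spaces. So is basic number theory, including Bertrand's postulate and Chebyshev's lower bound for the number of primes (even the prime number theorem is provable \cite{CD94}).

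What $\efa$ lacks is unbounded iteration. Each recursion below either has an explicit elementary bound or takes its values in a finite set fixed in advance, such as the set of partitions of a box. In the three main inductions (Theorem \ref{structure}, Proposition \ref{inverse} and Theorem \ref{szefa}) we say why the induction formula is bounded. The constants $c_0,c_1,\dots$ and those implicit in $O(\cdot)$ are standard natural numbers. We write $\E$ for the average over a finite set.

Let $p$ be an odd prime and $\Z_p=\Z/p\Z$. We identify $\Z_p$ with $[p]$, and regard functions on $\Z_p$ as periodic functions on $\Z$. Let $\|a\|$ be the distance from $a/p$ to the nearest integer. Fourier analysis takes place in the field $\Q[X]/(1+X+\dots+X^{p-1})$, whose elements are finite objects. We put $e(a)=X^a$, conjugate by $X\mapsto X^{-1}$, and write $|z|^2=z\bar z$. Inequalities involving $|z|$ abbreviate their squares. The following lemma, proved in the appendix, is the only analysis that we use.

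\begin{Lemma}[$\efa$]\label{order}
The self-conjugate elements form an ordered field, under an order which is elementary uniformly in $p$, such that $z\bar z\ge0$ for all $z$ and $2\|a\|\le|1-e(a)|\le7\|a\|$ for all $a\in\Z_p$.
\end{Lemma}

Summing a geometric series gives
\begin{equation}\label{geom}
|\E_{j<J}\,e(ja)|\le \frac1{J\|a\|}\qquad(a\ne0).
\end{equation}
We set $\hat f(\xi)=\E_{x\in\Z_p}f(x)e(-\xi x)$. The inversion formula and Parseval's identity are algebraic identities.

\begin{Definition}
A \emph{box} in $\Z^d$ is a product of $d$ progressions, its \emph{sides}, with the same common difference. Its \emph{width} is the least length of a side. A box in $\Z^0$ is a point, and counts as having arbitrarily large width. A function $\Z^d\to\Z_p$ is \emph{multiaffine} if it is a polynomial over $\Z_p$ of degree at most one in each variable.
\end{Definition}

A box with difference $q$ and width at least $sL$ can be \emph{cut}, that is partitioned, into boxes with difference $sq$ and side lengths in $[L,2L)$. We say that a partitioning procedure has \emph{cost} $\gamma$ if, for every $L\ge2$, it turns a box of width at least $L^\gamma$ into boxes of width at least $L$. Costs multiply when procedures are composed.

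\section{Sumsets and polynomials}

The results of this section are known. We include proofs so that the reader can see that they go through in $\efa$. For $E\subseteq\Z_p^2$, let $\en(E)$ be the number of solutions of $a+b=a'+b'$ in $E$. The first lemma combines the Balog--Szemer\'edi--Gowers theorem (see \cite{Gow01}) with the Pl\"unnecke--Ruzsa inequality, as proved by Petridis \cite{Pet12}.

\begin{Lemma}[$\efa$]\label{bsg}
Let $K\ge2$, and let $E\subseteq\Z_p^2$ be nonempty with $\en(E)\ge|E|^3/K$. There is $E'\subseteq E$ such that $|E'|\ge|E|/K^{c_0}$ and $|iE'-jE'|\le K^{c_0}|E|$ for all $i,j\le7$.
\end{Lemma}

\begin{proof}
Let $n=|E|$ and $\gamma=1/(2K)$. A difference is \emph{popular} if it has at least $\gamma n$ representations in $E-E$. At least $\gamma n^2$ pairs from $E$ have popular difference. For $v\in E$ let $N_v=\{a\in E: a-v\text{ is popular}\}$. Call a pair \emph{poor} if it lies in $N_v^2$ for fewer than $\gamma^2n/32$ values of $v$. If $N_v^2$ contains $P_v$ poor pairs, then $\E_v(|N_v|^2-16P_v)\ge\gamma^2n^2/2$. Fix $v$ with $|N_v|\ge\gamma n/2$ and $P_v\le|N_v|^2/16$.

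Let $E'$ consist of those $a\in N_v$ that form a poor pair with at most a quarter of $N_v$. Then $|E'|\ge|N_v|/2$. Given $a,a'\in E'$, half of the elements $b\in N_v$ form a poor pair with neither of them. So there are at least $(\gamma n/4)(\gamma^2n/32)^2$ triples $(u,b,u')$ for which $a-u$, $u-b$, $b-u'$ and $u'-a'$ are popular. Hence $a-a'$ has at least $n^7/K^{O(1)}$ representations in $4E-4E$, and $|E'-E'|\le K^{O(1)}n$.

Choose a nonempty $X\subseteq-E'$ minimizing $\kappa=|X+E'|/|X|$. Then $\kappa\le K^{O(1)}$. We claim that $|X+E'+S|\le\kappa|X+S|$ for all $S$. Adding a point $s$ to $S$ increases $|X+S|$ by $|X|-|X'|$, where $X'=\{x\in X:x+s\in X+S\}$. It increases $|X+E'+S|$ by at most $|X+E'|-|X'+E'|\le\kappa(|X|-|X'|)$. The claim follows by induction, and gives $|X+iE'|\le\kappa^i|X|$. Finally, write each $z\in iE'-jE'$ as $u_z-v_z$ with $u_z\in iE'$ and $v_z\in jE'$. The map $(x,z)\mapsto(x+u_z,x+v_z)$ is injective, so $|iE'-jE'|\le\kappa^{i+j}|X|$.
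\end{proof}

\begin{Lemma}[$\efa$]\label{weyl}
Let $\alpha\in\Z_p$, $d\ge1$ and $R\ge2$. There is $1\le s\le R^{16^d}$ with $\|\alpha s^d\|\le1/R$.
\end{Lemma}

\begin{proof}
Suppose not, and let $s$ range from $1$ to $Q=R^{16^d}$. Put $J=2R^2$. By \eqref{geom} we have $\E_s|\E_{j<J}e(j\alpha s^d)|^2\le1/(2J)$. The diagonal terms contribute $1/J$, so $|\E_se(j\alpha s^d)|\ge1/T_0$ for some $0<|j|<J$, where $T_0=2J$.

Suppose that $|\E_se(P(s))|\ge1/T$ and $Q\ge32T^3$, and let $H=8T^2$. Then we have $|\E_s\E_{h<H}e(P(s+h))|\ge1/(2T)$. By Cauchy--Schwarz there are distinct $h,h'<H$ with
\[ |\E_s\,e(P(s+h)-P(s+h'))|\ge1/(8T^2). \]
Apply this $d-1$ times, with $T_{i+1}=8T_i^2$, so that $8T_i\le R^{7\cdot2^i}$. We reach a linear polynomial with leading coefficient $\pm m\alpha$, where $1\le m\le d!\,T_0\cdots T_{d-1}\le R^{8\cdot2^d}$. By \eqref{geom}, $\|m\alpha\|\le T_{d-1}/Q\le R^{4\cdot2^d}/Q$. As $8d2^d\le16^d$, we get $m\le Q$ and $\|\alpha m^d\|\le m^{d-1}\|m\alpha\|\le1/R$, a contradiction.
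\end{proof}

\begin{Lemma}[$\efa$]\label{constant}
Let $P\colon\Z^d\to\Z_p$ be multiaffine, $d\ge1$ and $L\ge2$. Every box of width at least $L^{2^{16^d}}$ can be partitioned into boxes of width at least $L$ on each of which $\|P(x)-P(y)\|\le1/L$.
\end{Lemma}

\begin{proof}
We remove the $2^d-1$ nonconstant monomials one at a time, in order of nonincreasing degree. Suppose that on a box with difference $q$ we are to remove $\alpha\prod_{i\in I}x_i$, and that we aim for width $L'\ge L$. Let $R=(L')^{4d}$. By Lemma \ref{weyl} choose $s\le R^{16^d}$ with $\|\alpha(qs)^{|I|}\|\le1/R$, and cut the box into boxes with difference $qs$ and side lengths in $[L',2L')$. On such a box, with least point $b$,
\[ \Big\|\alpha\prod_{i\in I}(x_i-b_i)\Big\|\le(2L')^d/R\le2^{1-2d}/L. \]
Subtract this product from the polynomial. This removes the monomial and otherwise affects only terms of lower degree.

At the end $P$ is within $(2^d-1)2^{1-2d}/L\le1/(2L)$ of a constant on each box. One round has cost $4d16^d+1\le2^{7d}$, and $7d2^d\le16^d$.
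\end{proof}

\section{Positive definite functions}

\begin{Definition}
A function $f\colon\Z_p\to\Q$ is \emph{positive} if $\hat f(\xi)\ge0$ for all $\xi$ and $\sum_\xi\hat f(\xi)\le1$. In this case we let $\Spec_Kf=\{\xi:\hat f(\xi)\ge1/K\}$, a set of size at most $K$. A function $F\colon\Z_p^d\to\Q$ is \emph{admissible} if it is positive in each variable for all values of the other variables.
\end{Definition}

Admissible functions take values in $[-1,1]$, and remain admissible when a variable is fixed. We say that a list of functions \emph{covers} a set $S\subseteq\Z_p$ at $x$ if each element of $S$ is the value at $x$ of a function in the list.

\begin{Lemma}[$\efa$]\label{key}
Let $K\ge2$, $M=K^{c_1}\le p$, and let $F$ be admissible on $\Z_p^2$. There are $X,T\subseteq\Z_p$ of size at most $p/K$ with the following property. Suppose that $t\notin T$, $0<q<p$, $L\geq 1$, and
\begin{equation}\label{bohr}
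\|q\theta\|\le\frac1{ML}\quad\text{for all }\theta\in\bigcup_{|j|<M}\Spec_MF(\cdot,jt).
\end{equation}
Then for every progression $P$ with difference $q$ and length at most $L$ there is a list of at most $M$ affine functions which covers $\Spec_KF(x,\cdot)$ at every $x\in P\setminus X$.
\end{Lemma}

\begin{proof}
Let $g(x,\xi)=\E_tF(x,t)e(-\xi t)$ and $\Gamma=\{g\ge1/K\}$. Then $g\ge0$, and $g$ has sum at most $1$ on each \emph{column} $\{x\}\times\Z_p$. A \emph{graph} is a subset of $\Z_p^2$ that meets each column at most once.\smallskip

\emph{Step 1: decomposing $\Gamma$.} Write $F(x,t)=\sum_\theta a(\theta,t)e(\theta x)$. For a graph $E\subseteq\Gamma$ with $|E|\ge p/K$ we have
\[ \frac{|E|}K\le\sum_{z\in E}g(z)=\sum_{\theta,t}\frac{a(\theta,t)}p\sum_{(x,\xi)\in E}e(\theta x-\xi t). \]
The weights $a(\theta,t)/p$ lie in $[0,1/p]$ and have sum at most $1$. Two applications of Cauchy--Schwarz give $(|E|/K)^4\le p\en(E)$, so $\en(E)\ge|E|^3/K^5$. By Lemma \ref{bsg} there is $D=K^{O(1)}$, with $D\ge32K$, such that each such graph contains a subset, again called $E$, with
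\[ |E|\ge p/D,\qquad |iE-jE|\le Dp\quad(i,j\le7). \]
Remove such subsets from $\Gamma$ until the remainder meets fewer than $p/K$ columns, and let $X$ index those columns. As $|\Gamma|\le Kp$, we remove at most $D^2$ \emph{pieces}. Put $R=D^{13}$ and $M=D^{48}$; this defines $c_1$.

Fix a piece $E$. Since $E$ is a graph, each column of a set $V$ has at most $|V+E|/|E|$ points. Hence:
\begin{itemize}
\item[$(*)$] if $V$ is covered by $n$ translates of $iE-jE$, where $i,j\le6$, then each column of $V$ has at most $nD^2$ points.
\end{itemize}

\emph{Step 2: smoothing.} For a function $u$ on $\Z_p^2$ put
\[ u_t(x)=\sum_\xi u(x,\xi)e(\xi t),\quad Su(z)=\E_{a\in E}u(z+a),\quad Au(z)=\E_{a,b,c\in E}u(z+a-b+c). \]
Translating $u$ translates $u_t$ and multiplies it by a root of unity. The elements of $E$ lie in at least $p/D$ distinct columns. So Cauchy--Schwarz gives, for all $y$ and $t$,
\begin{equation}\label{smooth}
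|(Au)_t(y)|^2\le D\,\E_x|(Su)_t(x)|^2\le D\,\E_x|u_t(x)|^2.
\end{equation}
Note that $g_t=F(\cdot,t)$. Also, with $\eta=D^{-3}$,
\[ Ag(0,0)\ge\frac{\en(E)}{K|E|^3}\ge\frac{|E|}{K|E-E|}\ge\eta. \]

Starting from $U=\emptyset$, add a translate of $E$ to $U$ whenever it carries $g$-mass greater than $p/R$ outside $U$. The total mass is at most $p$, so we stop after at most $R$ steps. Let $g'=g1_U$ and $g''=g-g'$. Then $Ag'$ is supported on $V=U+E-2E$, which is covered by $R$ translates of $2E-2E$. On the other hand $Sg''\le D/R$ everywhere. Setting $\sigma(t)=D\,\E_x|(Sg'')_t(x)|^2$, we get from Parseval's identity
\[ \E_t\sigma(t)=\frac Dp\sum_zSg''(z)^2\le\frac{D^2}R=D^{-11}. \]

\emph{Step 3: choosing $t$.} Let $\Xi=\{\xi:(0,\xi)\in V+V-V\}$. By $(*)$, $|\Xi|\le R^3D^2=D^{41}$. Call $t$ \emph{good} for $E$ if
\begin{enumerate}[(i)]
\item $\|t\xi\|>3D^2/M$ for every nonzero $\xi\in\Xi$, and
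\item $\E_{j,j'<M}1_{j\ne j'}\,\sigma((j-j')t)\le D^{-7}$.
\end{enumerate}
Since $M\le p$, a random $t$ violates (i) with probability at most $D^{41}(6D^2/M+1/p)\le7D^{-5}$, and (ii) with probability at most $D^{-4}$. Let $T$ be the set of $t$ that fail to be good for some piece. Then $|T|\le2D^{-2}p\le p/K$.\smallskip

\emph{Step 4: finding a slope.} Let $t\notin T$ and assume \eqref{bohr}. Put $w(\xi)=|\E_{j<M}e(jt\xi)|^2$, and
\[ I(u,y)=\sum_\xi Au(y,\xi)w(\xi)=\E_{j,j'<M}(Au)_{(j-j')t}(y). \]
Thus $I(g,0)\ge\eta$. Let $y=nq$ with $0\le n\le L$. For $|j|<M$, Parseval's identity and \eqref{bohr} give
\[ \E_x|F(x+y,jt)-F(x,jt)|^2=\sum_\theta a(\theta,jt)^2|1-e(\theta y)|^2\le\frac{49}{M^2}+\frac4M. \]
Applying \eqref{smooth} to $g(\cdot+(y,0))-g$, we find $|I(g,y)-I(g,0)|^2\le53D/M\le\eta^2/16$. Moreover $0\le(Ag'')_0(y)\le1$, so \eqref{smooth} and (ii) give $I(g'',y)^2\le1/M+D^{-7}\le\eta^2/16$. Therefore $I(g',y)\ge\eta/2$.

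The column sums of $Ag'$ are at most $1$. Hence there is $\xi_n$ with $(nq,\xi_n)\in V$ and $w(\xi_n)\ge\eta/2$. By \eqref{geom}, $\|t\xi_n\|\le D^2/M$. For $n<L$ the element $\xi_n+\xi_1-\xi_{n+1}$ lies in $\Xi$, and so it is zero by (i). Thus $\xi_n=n\xi_1$ for all $n\le L$.

Let $x_0=\min P$. If $(x_0+nq,\xi)\in E$ with $0\le n<L$, then $(x_0,\xi-n\xi_1)\in E-V$. By $(*)$ this leaves at most $RD^2$ possibilities for $\xi-n\xi_1$. As $n=(x-x_0)/q$ is an affine function of $x=x_0+nq$, the part of $E$ above $P$ lies on $RD^2$ lines. All the pieces together need at most $RD^4\le M$ lines.
\end{proof}

Let $c_2=60c_1$ and $\lambda_d(K)=K^{c_2^d}$.

\begin{Theorem}[$\efa$]\label{structure}
Let $F$ be admissible on $\Z_p^{d+1}$, and let $K\ge2$. There is $Z\subseteq[p]^d$ with $|Z|\le p^d/K$ such that the following holds. For every $L\ge2$ and every box $B\subseteq[p]^d$ of width at least $L^{2^{\lambda_d(K)}}$ there are
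\begin{itemize}
\item a partition of $B$ into boxes of width at least $L$,
\item a set $Y\subseteq B$ with $|Y|\le|B|/K$, and
\item for each box $B'$ of the partition, a list of at most $\lambda_d(K)$ multiaffine functions which covers $\Spec_KF(h,\cdot)$ at every $h\in B'\setminus(Y\cup Z)$.
\end{itemize}
\end{Theorem}

\begin{proof}
Fix $p$ and a common denominator for the values of $F$. We use induction on $d$, for all $K$ and all admissible functions with this denominator. The induction formula is bounded, because these functions form a finite set and the cases $K>p$ and $L>p$ are trivial. For $d=0$ we list the elements of $\Spec_KF$ as constants.

Assume the result for $d$, and let $F(h,x,t)$ be admissible, where $h\in\Z_p^d$. Put
\[ M=(4K)^{c_1},\qquad K'=M^5,\qquad n=\lambda_d(K'). \]
Then $n\ge M^5$, $n\ge16^{d+1}$ and $n^4\le\lambda_{d+1}(K)$. We achieve cost $2^{n^4}$ and lists of size $n^4$. We may assume $p\ge M$, since otherwise no box is wide enough.

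For each $h$, apply Lemma \ref{key} to $F(h,\cdot,\cdot)$ with parameter $4K$, obtaining $X_h$ and $T_h$. Choose $t_0$ lying in $T_h$ for at most $p^d/(4K)$ values of $h$. Consider the admissible functions
\[ G_j(h,x)=F(h,x,jt_0)\quad(|j|<M),\qquad F_x(h,t)=F(h,x,t)\quad(x\in\Z_p). \]
The induction hypothesis with parameter $K'$ gives exceptional sets $Z(G_j)$ and $Z(F_x)$. Let $Z$ be the set of $(h,x)$ such that $x\in X_h$, or $t_0\in T_h$, or $h\in Z(F_x)$, or $h\in Z(G_j)$ for some $j$. Its density is at most $1/(2K)+2M/K'\le1/K$.

Let $G$ be one of the functions $G_j$, $F_x$. To \emph{process} $G$ on a box $B'\times P\subseteq[p]^d\times[p]$ with difference $q$, aiming for width $L'$, we do the following. Cut $B'$ into boxes with difference $q$ and side lengths in $[(L')^{2^n},2(L')^{2^n})$, and apply the induction hypothesis for $G$ to each of them. A resulting box has difference $sq$ with $s<2(L')^{2^n}$ (take $s=1$ if $d=0$). Cut its copy of $P$ into progressions with the same difference. Finally, \emph{discard} the points $(h,x)$ for which $h$ is in one of the sets $Y$ given by the induction hypothesis. Processing has cost $2^n+2\le2^{n+1}$ and discards a proportion at most $1/K'$ of the box.

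Now let $B$ be given. We refine it in four stages. Each operation is applied to every current box, and boxes inherit the lists of the boxes containing them. Let $L_1=L^{2^{(n+1)M^3}}$.\smallskip

\emph{Stage 1.} Process the functions $G_j$ in turn. Each box now has a list of at most $2Mn$ multiaffine functions $\theta(h)$. It covers $\bigcup_j\Spec_MG_j(h,\cdot)$ at $h$ whenever $(h,x)$ is a point of the box that is neither in $Z$ nor discarded. We call such points \emph{live}.\smallskip

\emph{Stage 2.} Apply Lemma \ref{constant} to $x\theta(h)$ for each $\theta$ in the list in turn, ending with width at least $2ML_1$. In a resulting box with difference $q$, comparing $(h,x)$ with $(h,x+q)$ shows that $\|q\theta(h)\|\le1/(2ML_1)$. Cut this box into boxes with difference $q$ and side lengths in $[L_1,2L_1)$.

Let $B'\times P$ be one of these. By Lemma \ref{key}, for each $h\in B'$ there are at most $M$ affine functions $\ell$ that cover $\Spec_KF(h,x,\cdot)$ at every $x\in P$ with $(h,x)$ live. For each of them put
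\[ P_{h,\ell}=\{x\in P:(h,x)\text{ is live and }\ell(x)\in\Spec_KF(h,x,\cdot)\}. \]

\emph{Stage 3.} Choose $S\subseteq P$ of size $M^3$ uniformly at random. Discard $\{h\}\times P_{h,\ell}$ whenever $|S\cap P_{h,\ell}|\le1$. If $y=|P_{h,\ell}|/|P|$, then $|S\cap P_{h,\ell}|$ has mean $yM^3$ and variance at most $yM^3$. By Chebyshev's inequality, $y\cdot\Pr(|S\cap P_{h,\ell}|\le1)\le4/M^3$. So we can fix $S$ for which a proportion at most $4/M^2$ of $B'\times P$ is discarded.\smallskip

\emph{Stage 4.} Within $B'\times P$, process the functions $F_a$, $a\in S$, in turn. We end with width at least $L$.\smallskip

Let $Y$ be the set of all discarded points. Its density in $B$ is at most $(2M+M^3)/K'+4/M^2\le1/K$. The total cost is at most $2$ to the power
\[ 2M(n+1)+2Mn\cdot16^{d+1}+n+M^3(n+1)\le n^4. \]

Suppose that $(h,x)\in B\setminus(Y\cup Z)$ and $\xi\in\Spec_KF(h,x,\cdot)$. Then $\xi=\ell(x)$ for some $\ell$ with $x\in P_{h,\ell}$, and there are distinct $a,b\in S\cap P_{h,\ell}$. We have $\ell(a)\in\Spec_KF_a(h,\cdot)$, and $h\notin Z(F_a)$ because $(h,a)\notin Z$. As $(h,x)$ was not discarded when $F_a$ was processed, $\ell(a)=\phi(h)$ for some $\phi$ in the list for $F_a$ inherited by the final box containing $(h,x)$. Likewise $\ell(b)=\psi(h)$ for some $\psi$ in its list for $F_b$. Therefore
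\[ \xi=\frac{(b-x)\phi(h)+(x-a)\psi(h)}{b-a}. \]
The right side is multiaffine in $(h,x)$, and each final box has at most $(M^3n)^2\le n^4$ such functions.
\end{proof}

\section{Szemer\'edi's theorem}

For $N\ge2$ let $p_N$ be the least prime that is at least $2N$, so $p_N\le4N$. We regard $f\colon[N]\to\Q$ as a function on $\Z_p$, $p=p_N$, by extending it by zero. Let
\[ u_d(f)=\E_{x\in\Z_p,\,h\in\Z_p^d}\prod_{\omega\in\{0,1\}^d}f(x+\omega\cdot h), \]
the $2^d$-th power of the Gowers norm. Suppose that $b_i\colon\Z_p^d\to[-1,1]$ does not depend on the $i$-th variable. Applying Cauchy--Schwarz once in each variable gives the usual inequality
\begin{equation}\label{gvn}
\Big|\E_{y\in\Z_p^d}f(y_1+\dots+y_d)\prod_{i=1}^db_i(y)\Big|^{2^d}\le u_d(f).
\end{equation}
All functions from now on are rational-valued. Let $c_3=4c_2$ and $\mu_d(K)=K^{c_3^{d^2}}$.

\begin{Proposition}[$\efa$]\label{inverse}
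Let $d\ge1$, $K,L\ge2$, $K^*=\mu_d(K)$ and $N\ge L^{2^{K^*}}$. Suppose that $f\colon[N]\to[-1,1]$ satisfies $u_d(f)\ge1/K$ and $\sum_{x<N}f(x)\ge-N/K^*$. Then there is a progression $P\subseteq[N]$ with
\[ \sum_{x\in P}f(x)\ge\frac{|P|}{K^*}+L. \]
\end{Proposition}

\begin{proof}
We use induction on $d$, for all $K,L,N$ below a fixed bound and all $f$ with values in a fixed finite set containing $0$. This is a bounded formula. For $d=1$ we have $|\sum f|\ge2N/K$. Hence $\sum f\ge2N/K$, and $P=[N]$ works.

Assume the result for $d$, and suppose that $u_{d+1}(f)\ge1/K$. Put
\[ n=\lambda_{d-1}(8K),\quad K_1=32K^2n,\quad K_2=(2K_1(8d)^d)^{2^d},\quad K'=\mu_d(K_2). \]
Then $K_1\le K^{c_2^d}$ and $K_2\le K^{c_3^d}$, so $(K')^3\le\mu_{d+1}(K)$. Since the statement gets weaker as $K^*$ grows, we may prove it with $K^*=(K')^3$. Put
\[ L_1=L^{2^{K'}},\qquad L_2=16dL_1,\qquad L_3=L_2^{2^{16^d}}. \]
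As $K'\ge n$ and $K'\ge16^d$, we have $L_3^{2^n}\le L^{2^{3K'+1}}\le N$.

Let $p=p_N$, and for $h\in\Z_p^d$ let
\[ \Phi(h)=\E_x\prod_{\omega\in\{0,1\}^d}f(x+\omega\cdot h). \]
As a function of $h_i$ this is $\E_xf'(x)f'(x+h_i)$ for some $f'$ bounded by $1$, with Fourier coefficients $|\widehat{f'}(\xi)|^2$. So $\Phi$ is admissible. Write $h=(h',t)$ with $t\in\Z_p$, and let $\hat\Phi(h',\xi)$ be the Fourier transform in $t$. We have
\[ 1/K\le u_{d+1}(f)=\E_h\Phi(h)^2=\E_{h'}\sum_\xi\hat\Phi(h',\xi)^2\le\E_{h'}\max_\xi\hat\Phi(h',\xi). \]
Thus $\Spec_{2K}\Phi(h',\cdot)$ is nonempty for a proportion at least $1/(2K)$ of all $h'$.

Apply Theorem \ref{structure} with parameter $8K$ to $[p]^{d-1}$, and average. We obtain a box $B'$ of width at least $L_3$ and a multiaffine $\phi$ such that a proportion at least $1/(4Kn)$ of the points $h'\in B'$ are \emph{good}, meaning that $\hat\Phi(h',\phi(h'))\ge1/(2K)$. Take a progression $P'\subseteq[p]$ of length $L_3$ such that $B'\times P'$ is a box. Apply Lemma \ref{constant} to $t\phi(h')$ on this box to get width $L_2$. Then cut into side lengths in $[L_1,2L_1)$, keeping the differences.

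In one of the resulting boxes $B''\times P''$ the good $h'$ still have proportion at least $1/(4Kn)$. Its difference $q$ satisfies $q(L_2-1)<p$, so $2dL_1q\le N$. For $h'\in B''$ we have $|\E_{t\in P''}e(t\phi(h'))|\ge1-7/L_2\ge1/2$. By positivity,
\[ \E_{h'\in B''}\E_{t,t'\in P''}\Phi(h',t-t')=\E_{h'\in B''}\sum_\xi\hat\Phi(h',\xi)\,|\E_{t\in P''}e(\xi t)|^2\ge\frac1{K_1}. \]
Fixing $t'$, we get a box $B=a+q([m_1]\times\dots\times[m_d])$, with $L_1\le m_i<2L_1$, on which $\Phi$ has average at least $1/K_1$.

Let $N'=m_1+\dots+m_d$, and for $x\in\Z_p$ define $f_x\colon[N']\to[-1,1]$ by $f_x(y)=f(x+qy)$. In the product defining $\Phi$, each factor with $\omega\ne(1,\dots,1)$ is independent of some $h_i$. After a translation in $x$ we therefore have
\[ \E_x\,\E_{y\in[m_1]\times\dots\times[m_d]}f_x(y_1+\dots+y_d)\prod_ib_{i,x}(y)\ge1/K_1, \]
where $|b_{i,x}|\le1$ and $b_{i,x}$ does not depend on $y_i$. The inner average is at least $1/(2K_1)$ for a proportion at least $1/(2K_1)$ of all $x$. For these $x$ we apply \eqref{gvn} modulo $p_{N'}\le8dL_1$. The condition $y_i<m_i$ is absorbed into some $b_{j,x}$ with $j\ne i$; for $d=1$ it is enforced by the support of $f_x$. We get $u_d(f_x)\ge1/K_2$.

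Suppose that the conclusion fails for $f$. The progression $x+q[N']$ has diameter less than $N$, so it meets at most one of the intervals $[N]+jp$. Hence
\begin{equation}\label{noinc}
\sum_{y\in P}f_x(y)<|P|/K^*+L\quad\text{for all $x$ and all progressions }P\subseteq[N'].
\end{equation}
Since $N'\ge L_1\ge K^*L$, the mean of each $f_x$ on $[N']$ is at most $2/K^*$. The average of these means over $x$ is $\sum f/p\ge-1/K^*$. By Markov's inequality, the proportion of $x$ with mean below $-1/K'$ is at most $3K'/K^*<1/(2K_1)$. So some $f_x$ has mean at least $-1/K'$ and satisfies $u_d(f_x)\ge1/K_2$. As $N'\ge L^{2^{K'}}$, the induction hypothesis applies to $f_x$ and contradicts \eqref{noinc}.
\end{proof}

For a prime $p>k\ge3$ and functions $f_j$ on $\Z_p$, let
\[ \Lambda(f_0,\dots,f_{k-1})=\E_{x,y}\prod_{j<k}f_j(x+jy),\qquad\Lambda(f)=\Lambda(f,\dots,f). \]
For $x\in\Z_p^k$ put $\psi_j(x)=\sum_{i<k}(j-i)x_i$. The form $\psi_j$ involves all the variables except $x_j$, and
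\begin{equation}\label{forms}
\Lambda(f_0,\dots,f_{k-1})=\E_{x\in\Z_p^k}\prod_{j<k}f_j(\psi_j(x)).
\end{equation}
Note also that if $p\ge2N$, then a progression modulo $p$ inside $[N]$ is a progression in $\Z$, possibly reversed.

\begin{Theorem}[$\efa$]\label{szefa}
Let $r\ge2$ and $k\ge3$. Szemer\'edi's theorem holds with $N_0=2^{2^{r^G}}$, where $G=2^{c_4k^2}$. Hence van der Waerden's theorem holds with the same bound.
\end{Theorem}

\begin{proof}
Let $K=(32k^2r^k)^{2^{k-1}}$, $K^*=\mu_{k-1}(K)$ and $L_i=2^{2^{iK^*}}$. Then $L_{i+1}=L_i^{2^{K^*}}$, and $L_{K^*}\le N_0$ for a suitable $c_4$.

Suppose that $N\ge L_{i+1}$ and that $A\subseteq[N]$ has density $\alpha\ge1/r$ and contains no progression of length $k$. Work modulo $p=p_N$. At least $N^2/k$ pairs from $[N]$ are congruent modulo $k-1$, so $\Lambda(\alpha1_{[N]})\ge1/(16kr^k)$. On the other hand $\Lambda(1_A)\le N/p^2\le1/(32kr^k)$. Let $f=1_A-\alpha1_{[N]}$. By telescoping, $|\Lambda(f_0,\dots,f_{k-1})|\ge1/(32k^2r^k)$ for some functions bounded by $1$ with $f_j=f$ for some $j$. Fix $x_j$ in \eqref{forms} and rescale the other variables. Then \eqref{gvn} gives $u_{k-1}(f)\ge1/K$. By Proposition \ref{inverse} there is a progression of length at least $L_i$ on which $A$ has density at least $\alpha+1/K^*$.

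Now let $N\ge N_0$ and let $A\subseteq[N]$ be a counterexample. By induction on $i\le K^*$, there is a progression in $[N]$ of length at least $L_{K^*-i}$ on which $A$ has density at least $1/r+i/K^*$. This is a bounded formula, and it is absurd for $i=K^*$.
\end{proof}

\section{The Green--Tao theorem}

Fix $k\ge3$ and let $m=k2^{k-1}$. Take two copies of each variable $x_i$. Substituting copies for the variables of $\psi_0,\dots,\psi_{k-1}$ in all possible ways gives a family $\Psi$ of $m$ linear forms in $2k$ variables. Distinct forms involve distinct sets of variables, so they are pairwise independent modulo every prime greater than $k$.

\begin{Definition}[\cite{CFZ15}]
A function $\nu\ge0$ on $\Z_p$ is \emph{$\eta$-pseudorandom} if, for every $\Psi'\subseteq\Psi$, the average of $\prod_{\psi\in\Psi'}\nu\circ\psi$ over $\Z_p^{2k}$ is within $\eta$ of $1$.
\end{Definition}

We first show that the relative Szemer\'edi theorem of \cite{CFZ15} holds in $\efa$. The proof follows \cite{CFZ15, Zha14}, except that the dense model is built by a boosting argument in the style of \cite{TTV09}.

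\begin{Proposition}[$\efa$]\label{relative}
For all $r\ge2$ there is $\eta>0$, with $1/\eta$ an integer, such that the following holds. If $p>1/\eta$ is prime, $\nu$ is $\eta$-pseudorandom on $\Z_p$, $0\le f\le\nu$ and $\E f\ge1/r$, then $\Lambda(f)\ge\eta$.
\end{Proposition}

\begin{proof}
Let $N_0$ be given by Theorem \ref{szefa} for density $1/(8r)$. Put
\[ \delta=\frac1{8rN_0^2(4r)^k},\quad\gamma=\frac\delta{200},\quad\varepsilon=\gamma^{2^k},\quad n=\frac5\varepsilon,\quad\rho=\frac1{4n2^{n^2}},\quad\eta=\rho^{2^{k-1}}. \]
Write $\nu_j=\nu\circ\psi_j$, and similarly for other functions.\smallskip

\emph{Step 1: if $0\le g\le1$ and $\E g\ge1/(2r)$, then $\Lambda(g)\ge\delta$.} This is Varnavides' averaging argument. The set $S=\{g\ge1/(4r)\}$ has density at least $1/(4r)$. For random $x,y\in\Z_p$, with probability at least $1/(8r)$ the set $\{i<N_0:x+iy\in S\}$ has density at least $1/(8r)$, and so contains a progression of length $k$. There are fewer than $N_0^2$ such progressions, and for each of them the image under $i\mapsto x+iy$ is uniformly distributed. The claim follows.\smallskip

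\emph{Step 2: removing a factor $\nu_j$.} Fix $j<k$. For $i\ne j$ and $\sigma<2$, let $v_{i,\sigma}$ be a function on $\Z_p^k$ which does not depend on $x_i$ and whose absolute value is majorized either by $\nu_i$ or by $1$. Let $V_\sigma=\E_{x_j}\prod_{i\ne j}v_{i,\sigma}$. We claim that
\begin{equation}\label{slf}
|\E(\nu_j-1)V_0V_1|\le4\rho.
\end{equation}
Expand the left side using two copies of $x_j$, and apply Cauchy--Schwarz for each $i\ne j$ in turn. At step $i$, the copies of $v_{i,0}$ and $v_{i,1}$ do not involve $x_i$. We use the product of their majorants, which has mean at most $2$, as the weight, and we duplicate $x_i$ in all other factors. So consecutive averages $Q,Q'$ satisfy $Q^2\le2Q'$. The last average contains only majorants and $2^{k-1}$ copies of $\nu_j-1$. It expands into $2^{2^{k-1}}$ terms, each within $\eta$ of $1$, with signs summing to zero. Hence the initial average $Q$ satisfies $(|Q|/2)^{2^{k-1}}\le2^{2^{k-1}}\eta$, which is \eqref{slf}.\smallskip

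\emph{Step 3: a dense model.} A \emph{test function} is a function of the form
\[ \phi(y)=\E\Big(\prod_{i=1}^{k-1}b_i(x)\Bigm|x_1+\dots+x_{k-1}=y\Big), \]
where $b_i\colon\Z_p^{k-1}\to\{-1,1\}$ does not depend on $x_i$. Test functions form a finite set, closed under negation and containing $1$. A product of two of them is an average of test functions: write the second tuple of variables as $x+z$, where $\sum z_i=0$, and fix $z$. By \eqref{slf}, with $V_1=1$ and after rescaling, $|\E(\nu-1)\phi|\le4\rho$ for every test function $\phi$, and hence for every product of test functions.

We claim that some $g\colon\Z_p\to[0,1]$ satisfies $|\E(f-g)\phi|\le\varepsilon$ for all test functions $\phi$. Suppose not. For $t<n^2$ let $s_t=\sum_{i<t}\phi_i$, let $g^t$ be $s_t/n$ truncated to $[0,1]$, and choose a test function $\phi_t$ with $\E(f-g^t)\phi_t>\varepsilon$. Put $s=\sum_{t<n^2}\phi_t$ and $s^+=\max(s,0)$.

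Let $H(a)$ be $0$ for $a\le0$, $a^2/(2n)$ for $0\le a\le n$, and $a-n/2$ for $a\ge n$. Then $H(s_t+\phi_t)\le H(s_t)+g^t\phi_t+1/(2n)$ and $H(s)\ge s^+-n/2$. Summing over $t$ gives $\sum_tg^t\phi_t\ge s^+-n$. Since $fs\le\nu s^+$,
\[ 5n<\sum_t\E(f-g^t)\phi_t\le\E(\nu-1)s^++n. \]
Now consider
\[ \tilde s=\sum_{\sigma\in\{-1,1\}^{n^2}}\Big(\sum_t\sigma_t\Big)^+\prod_t\frac{1+\sigma_t\phi_t}2. \]
At each point this is the expected positive part of a sum of $n^2$ independent signs with means $\phi_t$. That sum has variance at most $n^2$, so $|\tilde s-s^+|\le n$. Expanding the products gives $|\E(\nu-1)\tilde s|\le4\rho n^22^{n^2}=n$. Thus $\E(\nu-1)s^+\le n+n\E(\nu+1)\le4n$, a contradiction.\smallskip

\emph{Step 4: counting.} Fix $g$ as in Step 3. For $j\le k$ let $\Delta_j$ be the maximum of
\[ \Big|\E\Big(\prod_{i<j}f_i-\prod_{i<j}g_i\Big)\prod_{j\le i<k}b_i\Big| \]
over functions $b_i\colon\Z_p^k\to[-1,1]$ not depending on $x_i$. By linearity the maximum is attained with values $\pm1$. We have $\Delta_0=0$ and $\Delta_k=|\Lambda(f)-\Lambda(g)|$. Given $b_i$ for $i>j$, put
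\[ F=\E_{x_j}\prod_{i<j}f_i\prod_{i>j}b_i,\qquad G=\E_{x_j}\prod_{i<j}g_i\prod_{i>j}b_i,\qquad\nu'=\E_{x_j}\prod_{i<j}\nu_i. \]
The expression to be bounded for $\Delta_{j+1}$ is $\E f_j(F-G)+\E(f_j-g_j)G$. The second term has absolute value at most $\varepsilon$, by Step 3 and rescaling. For the first, Cauchy--Schwarz and \eqref{slf} give
\[ (\E f_j(F-G))^2\le2\,\E\nu_j(F-G)^2\le2\,\E(F-G)^2+32\rho. \]
Let $F'$ be $F$ truncated to $[-1,1]$. Since $|F|\le\nu'$, we have $\E(F-F')^2\le\E(\nu'-1)^2\le3\eta$. The function $(F'-G)/2$ can serve as $b_j$, so
\[ \E(F-G)^2=\E(F-G)(F'-G)+\E(F-G)(F-F')\le2\Delta_j+\tfrac12\E(F-G)^2+\tfrac32\eta. \]
Hence $\E(F-G)^2\le4\Delta_j+3\eta$, and altogether $\Delta_{j+1}^2\le16\Delta_j+78\varepsilon$. By induction $\Delta_j\le100\gamma^{2^{k-j}}$, so $\Delta_k\le\delta/2$. As $\E g\ge\E f-\varepsilon\ge1/(2r)$, Step 1 gives $\Lambda(f)\ge\delta/2\ge\eta$.
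\end{proof}

Our majorant is Selberg's sieve weight, written in terms of Ramanujan sums (compare \cite{GT06}). The letter $\ell$ now denotes a prime, and $\varphi$ is Euler's function. Given $w$, $b$ and $R$, let $W=\prod_{\ell\le w}\ell$, and let $\mathcal R$ be the set of squarefree $s\le R$ coprime to $W$. For $n\in\Z$ define
\[ y_\ell(n)=\begin{cases}-1&\text{if }\ell\mid Wn+b,\\ \frac1{\ell-1}&\text{otherwise,}\end{cases}\qquad y_s=\prod_{\ell\mid s}y_\ell, \]
and
\[ G=\sum_{s\in\mathcal R}\frac1{\varphi(s)},\qquad\nu(n)=\frac1G\Big(\sum_{s\in\mathcal R}y_s(n)\Big)^2. \]
If $Wn+b$ is a prime greater than $R$, then $\nu(n)=G$. Grouping integers by their sets of prime factors, we see that
\begin{equation}\label{G}
\frac W{\varphi(W)}\,G\ge\sum_{s\le R\text{ squarefree}}\frac1{\varphi(s)}\ge\sum_{1\le n\le R}\frac1n\ge\frac{\log R}2.
\end{equation}

\begin{Lemma}[$\efa$]\label{sieve}
Let $w\ge4^{m+2}$ and $R\ge8kw^2$, and let $p\ge R^{5m}$ be prime. The restriction of $\nu$ to $[p]$, as a function on $\Z_p$, is $(20\cdot4^m/w)$-pseudorandom.
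\end{Lemma}

\begin{proof}
Let $\chi_1,\dots,\chi_h$ be distinct forms from $\Psi$ with arbitrary integer constants added. We first average $\prod_i\nu(\chi_i)$ over a full period. Expanding gives the sum of the terms
\[ G^{-h}\,\E\prod_{i\le h}y_{s_i}(\chi_i)y_{s_i'}(\chi_i)\qquad(s_i,s_i'\in\mathcal R). \]
By the Chinese remainder theorem each average is a product of factors, one for each prime $\ell>w$. Modulo $\ell$ the values $\chi_i$ are uniform and pairwise independent, and
\[ \E y_\ell=0,\qquad\E y_\ell^2=\frac1{\ell-1},\qquad\E|y_\ell|=\frac2\ell,\qquad|y_\ell|\le1. \]
Call $\ell$ \emph{shared} if it divides $s_is_i'$ for at least two indices $i$. The factor at a shared prime has absolute value at most $4/\ell^2$. If $\ell$ divides $s_is_i'$ for just one $i$, the factor is $1/(\ell-1)$ when $\ell$ divides both $s_i$ and $s_i'$, and $0$ otherwise.

So in a nonzero term with set of shared primes $S$, the numbers $s_i$ and $s_i'$ have the same part $t_i\in\mathcal R$ coprime to $S$. The term is determined by the $t_i$ and by one of at most $4^m$ divisibility patterns for each $\ell\in S$. Its absolute value is at most $\prod_i(G\varphi(t_i))^{-1}\prod_{\ell\in S}4/\ell^2$. The terms with $S\ne\emptyset$ therefore contribute at most
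\[ \prod_{w<\ell\le R}\Big(1+\frac{4^{m+1}}{\ell^2}\Big)-1\le\frac{8\cdot4^m}w \]
in absolute value. The terms with $S=\emptyset$ sum to the probability that $t_1,\dots,t_h$ are pairwise coprime, when they are drawn independently from $\mathcal R$ with weights $1/(G\varphi(t))$. Since $\Pr(\ell\mid t)\le1/(\ell-1)$, this probability is at least $1-m^2/w$.

Next, partition $[p]$ into $w$ intervals with lengths between $p/(2w)$ and $2p/w$. This partitions $[p]^{2k}$ into \emph{cells}. The expansion above has at most $R^{2m}$ terms, each the average of a function bounded by $1$ with period at most $R^{2m}$ in each variable. Replacing the full period by a cell changes the total by at most $8kwR^{4m}/p\le1/w$. Thus on every cell the average of $\prod_i\nu(\chi_i)$ is within $10\cdot4^m/w\le1$ of $1$.

It remains to reduce the forms modulo $p$. A form $\psi\in\Psi$ varies by at most $2k^2p/w<p$ on a cell. Call a cell \emph{bad} if some $\lfloor\psi/p\rfloor$ is not constant on it. At each point of a bad cell some $\psi$ is within $2k^2p/w$ of a multiple of $p$, so the bad cells have total measure at most $5mk^2/w$. On the other cells, reduction modulo $p$ just adds a constant to each form. On a bad cell it adds one of two constants, so the average there is at most $2^{m+1}$. Since $mk^2\le2^m$, the bad cells add an error of at most $10\cdot4^m/w$.
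\end{proof}

\begin{Theorem}[$\efa$]\label{gtefa}
The Green--Tao theorem holds.
\end{Theorem}

\begin{proof}
Given $r$, let $\eta$ be given by Proposition \ref{relative} for density $1/(320mr)$, and let $w=20\cdot4^m/\eta$. Let $A\subseteq[M]$ be a set of at least $M/(r\log M)$ primes. Put $N=\lceil M/W\rceil$ and $p=p_N$, and let $R$ be greatest with $R^{5m}\le p$. Once $M$ exceeds an elementary function of $r$ and $k$, we have
\[ 8kw^2\le R\le|A|/2,\qquad p\le8M/W,\qquad M\le p^2. \]
The last inequality gives $\log M\le10m\log R$.

Choose $b<W$ such that at least $|A|/(2\varphi(W))$ elements of $A$ exceed $R$ and are congruent to $b$ modulo $W$. For $n\in[p]$, let $f(n)=G$ if $Wn+b$ is such an element, and $f(n)=0$ otherwise. Then $0\le f\le\nu$ and $f$ is supported on $[N]$. By \eqref{G},
\[ \E f\ge\frac{G|A|}{2\varphi(W)p}\ge\frac{\log R}{32r\log M}\ge\frac1{320mr}. \]
Lemma \ref{sieve} and Proposition \ref{relative} give $\Lambda(f)\ge\eta$. The terms with common difference $0$ contribute at most $G^k/p\le R^k/p<\eta$. So the support of $f$ contains a progression of length $k$, and hence so does $A$.
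\end{proof}

Theorems \ref{szefa} and \ref{gtefa} together prove Theorem \ref{main}. By Chebyshev's bound, $\efa$ also proves that the primes contain arbitrarily long progressions.

\section{Van der Waerden's theorem vs exponentiation}\label{reversal}

We now work over $\vz$, the two-sorted theory of numbers and finite sets with comprehension and induction for bounded formulas without set quantifiers \cite{CN10}. It is conservative over $\mathsf I\Delta_0$. It defines the graph of exponentiation and the digits of a number, and it proves the pigeonhole principle for sets of logarithmic size \cite{HP93, CN10}. In $\vz+\exp$ every finite set is coded by a number, so the theorems of $\efa$ apply to it.

Following \cite{Frit17}, $\bl_f$ says that for every $r>0$ there is $N$ such that each $r$-coloring of $[N]$ has a homogeneous set $H$ with $|H|>f(d)$. Here $d$ is the largest gap between consecutive elements of $H$, and $d=1$ if $|H|\le1$. As $\vz$ cannot count, we take $H$ to be given by its increasing enumeration. Thus $\bl_{\mathrm{id}}$ asks for a homogeneous sequence $x_0<\dots<x_d$, for some $d\ge1$, with all gaps at most $d$.

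\begin{Theorem}\label{equiv}
The following statements are equivalent over $\vz$:
\begin{enumerate}[$(1)$]
\item $\exp$;
\item for all $r,k$ there is $N$ such that each $r$-coloring of $[N]$ is constant on a progression of $k$ primes;
\item the finite van der Waerden theorem;
\item $\bl_{\mathrm{id}}$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Theorem \ref{gtefa} and Chebyshev's bound give $(1)\imp(2)$, and $(2)\imp(3)$ is trivial. The implication $(1)\imp(4)$ is proved in \cite{Frit17}. We assume that $2^b$ does not exist, and refute $(3)$ and $(4)$ with a missing digit coloring.

Let $N\ge1$ be arbitrary, and let $b^s$ be the least power of $b$ with $b^s\ge bN$. Then $2^s$ exists, so $s<b$. Write each $x<N$ with $s$ digits in base $b$. Some number in $[s+1]$ is not a digit of $x$; let $C(x)<b$ be the least one. The coloring $C$ exists by bounded comprehension.

We claim that if $H$ is $C$-homogeneous with gaps at most $d$, where $1\le d<N$, then
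\begin{equation}\label{diam}
\max H-\min H<b^2d.
\end{equation}
Let $b^i$ be the least power of $b$ with $b^i\ge d$. Then $b^i<bd$ and $i<s$. The numbers whose $i$-th digit is the color of $H$ form blocks of length $b^i$, repeated with period $b^{i+1}$. The set $H$ meets no block, and its gaps are too small to jump over one. So its diameter is less than $b^{i+1}<b^2d$.

By \eqref{diam}, $C$ is not constant on any progression of length $b^2+1$. As $N$ was arbitrary, $(3)$ fails for $r=b$ and $k=b^2+1$. Next color $x$ by the pair $(C(x),x\bmod b^2)$. A homogeneous sequence $x_0<\dots<x_d$ has $x_d-x_0\ge b^2d$, so by \eqref{diam} it has a gap greater than $d$. Thus $(4)$ fails for $r=b^3$.
\end{proof}

\begin{Corollary}
Over $\vz$, the finite Brown lemma implies the finite van der Waerden theorem. The converse holds for $\bl_{\mathrm{id}}$ and fails for $\bl_{d\mapsto2^d}$.
\end{Corollary}

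\begin{proof}
Use Theorem \ref{equiv}, the conservativity of $\vz+\exp$ over $\efa$, and the fact that $\efa$ does not prove $\bl_{d\mapsto2^d}$ \cite{Frit17}.
\end{proof}

Our argument is one-dimensional, and it leaves the following problem open. A positive answer would require elementary bounds, which as far as we know have not been found.

\begin{Question}
Does $\efa$ prove the multidimensional van der Waerden theorem, or the Hales--Jewett theorem?
\end{Question}

\appendix

\section{Roots of unity}

\begin{proof}[Proof of Lemma \ref{order}]
We work in a model of $\efa$. Je\v r\'abek \cite{Jer23} constructs $\exp$, $\sin$ and $\pi$ over the completion of the rationals of any model of the weaker theory $\mathsf{VTC}^0$. He proves the functional equation and the periodicity of $\exp$, and shows that these functions have rational approximations to within $2^{-n}$ that are definable in the theory, and so elementary.

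Let $\zeta^a=\exp(2\pi ia/p)$. For a polynomial $z=\sum z_aX^a$ with rational coefficients, let $z(\zeta)$ be the limit of the sums obtained by replacing each $\zeta^a$ by its approximations. Evaluation is a ring homomorphism, it has elementary approximations, and $|z(\zeta)|\le\sum|z_a|$. Since $\zeta^p=1$ and $\zeta\ne1$, it factors through $\Q[X]/(1+X+\dots+X^{p-1})$, and it commutes with conjugation. We order the self-conjugate elements by their values.

This order is elementary. Indeed, $1+X+\dots+X^{p-1}$ is irreducible by Eisenstein's criterion. So Euclid's algorithm computes an inverse $z'$ of any nonzero $z$ in at most $p$ steps, with coefficients of elementary size. Then $|z(\zeta)|\ge1/\sum|z'_a|$, and a single approximation of $z(\zeta)$ determines its sign.

Finally $(z\bar z)(\zeta)=|z(\zeta)|^2\ge0$, and $|1-\zeta^a|=2\sin(\pi\|a\|)$. The alternating Taylor series give $3<\pi<3.2$, and $x-x^3/6\le\sin x\le x$ for $0\le x\le1.6$. Hence $2\|a\|\le|1-\zeta^a|\le7\|a\|$.
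\end{proof}

\end{document}
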